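\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\veps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Hcurl}[1]{H(\operatorname{curl};#1)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Scalar curvature and Runge approximation]{On scalar curvature, unique continuation and Runge approximation in H\"older continuous anisotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Unique continuation; Runge approximation; Maxwell's equations; Scalar curvature}

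\begin{abstract}
Unique continuation can fail in $\R^3$ for anisotropic coefficients that are H\"older continuous of every order below one. We show that it holds if the H\"older exponent is close to one and the scalar curvature of the underlying metric is bounded below in the weak sense. We obtain H\"older propagation of smallness for the conductivity equation and for the time-harmonic Maxwell equations with scalar impedance, and deduce Runge approximation with polynomial cost. The Carleman weights are constructed by duality from the level set inequality behind the spacetime positive mass theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
We study the time-harmonic Maxwell system
\begin{equation}\label{eq_M}
\mathcal M(E,H):=\big(\nabla\times E-i\omega\mu H,\ \nabla\times H+i\omega\veps E\big)=J
\end{equation}
in an open subset of $\R^3$. The frequency $\omega\neq0$ is real, and $\veps$ and $\mu$ are real positive definite matrix fields.

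Runge approximation for \eqref{eq_M} is dual to unique continuation. For Lipschitz coefficients there is a three ball inequality due to Nguyen and Wang \cite{NW}. Harrach, Lin and Liu \cite{HLL} used unique continuation to obtain Runge approximation and localized fields. Pohjola \cite{Po} made the approximation quantitative, following the scalar result of R\"uland and Salo \cite{RS}.

The Lipschitz assumption comes from the theory of second order elliptic equations \cite{AKS,GL}. It cannot be replaced by H\"older continuity of any order $\alpha<1$, as shown by the examples of Pli\'s, Miller and Mandache \cite{Pl,Mi,Ma}, and of Demchenko \cite{De} for \eqref{eq_M}. Our aim is to show that in three dimensions a one-sided bound on the scalar curvature rules out such examples when $\alpha$ is close to one.

\bigskip\noindent
We consider media with scalar impedance, that is
\begin{equation}\label{eq_medium}
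\veps=a\,g^{-1},\qquad \mu=a'g^{-1},
\end{equation}
where $g$ is a Riemannian metric and $a,a'$ are positive functions. We call the medium \emph{$\alpha$-admissible} if $g,a,a'\in C^{\alpha}_{loc}$, and every point has a neighborhood in which one of the following holds.
\begin{itemize}
\item[(S)] The metric $g$ is a uniform limit of smooth metrics whose scalar curvatures have a common lower bound.
\item[(W)] The metric $g$ is in $W^{1,p}$ for some $p>3$.
\end{itemize}
Condition (S) is a standard weak form of a lower scalar curvature bound, see \cite{Gr,Ba,BG}. Condition (W) is a by-product, since such metrics are locally conformal to scalar flat ones.

Let $\Omega$ be a bounded Lipschitz domain in which the boundary value problem for \eqref{eq_M} with data $\nu\times E$ is well-posed, and let $\Gamma\subset\p\Omega$ be open and non-empty. For an open set $A\subset\subset\Omega$, let $\mathcal S_A$ be the space of solutions of $\mathcal M(E,H)=0$ in $\Hcurl A^2$. Let $\mathcal S_\Omega$ be the space of solutions in $\Hcurl\Omega^2$ with $\supp(\nu\times E|_{\p\Omega})\subset\Gamma$.

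\begin{thm}\label{thm_runge}
There is an absolute constant $\alpha<1$ with the following property. Suppose that the medium is $\alpha$-admissible near $\ov\Omega$. Let $A\subset\subset A'\subset\subset\Omega$ be open sets, with $\Omega\setminus\ov A$ connected. Then there are $C,m>0$ such that for every $U\in\mathcal S_{A'}$ and $j\geq1$ there is $U_j\in\mathcal S_\Omega$ with
$$
\|U-U_j\|_{\Hcurl A^2}\leq\frac Cj\|U\|_{L^2(A')},\qquad
\|U_j\|_{\Hcurl\Omega^2}\leq Cj^m\|U\|_{L^2(A)}.
$$
If $A$ has Lipschitz boundary, then $\mathcal S_\Omega|_A$ is dense in $\mathcal S_A$.
\end{thm}

\noindent
This is a consequence of the following estimate, which is the main result of the paper.

\begin{thm}\label{thm_ucp}
There is an absolute constant $\alpha<1$ with the following property. Suppose that the medium is $\alpha$-admissible in a connected open set $D\subset\R^3$. Let $B\subset D$ be a ball and let $D'\subset\subset D$. Then there are $C>0$ and $\theta\in(0,1)$ such that every $U\in L^2(D)^6$ with $\mathcal MU=J\in L^2(D)^6$ satisfies
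\begin{equation}\label{eq_ucp}
\|U\|_{L^2(D')}\leq C\big(\|U\|_{L^2(B)}+\|J\|_{L^2(D)}\big)^{\theta}\big(\|U\|_{L^2(D)}+\|J\|_{L^2(D)}\big)^{1-\theta}.
\end{equation}
The same estimate holds, with $J=0$, for $U=\nabla u$ when $u\in H^1(D)$ and $\nabla\cdot(\veps\nabla u)=0$. In particular both equations have the weak unique continuation property.
\end{thm}

\noindent
If (S) holds on all of $D$, then $C$ and $\theta$ depend only on the sets, on $\omega$, on the ellipticity and $C^\alpha$ bounds of $g,a,a'$, and on the lower bound for the scalar curvature. The theorem thus also gives a new uniform three ball inequality for gradients of harmonic functions of smooth metrics.

Below Lipschitz regularity, Jeznach \cite{Je} proved unique continuation for moduli of continuity that satisfy the Osgood condition, and the preprint \cite{X} treats scalar $C^{1/2}$ conductivities. Neither covers anisotropic H\"older coefficients. Unique continuation under lower bounds on the Ricci curvature is discussed by Deng and Zhao \cite{DZ}. We are not aware of an earlier result that uses only the scalar curvature.

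The results have some limitations. The proof gives $\alpha=1-10^{-4}$, which we have not tried to optimize, and we do not know the best exponent. We do not prove strong unique continuation, and we do not treat media in which $\veps$ and $\mu$ fail to be proportional.

\bigskip\noindent
Let us describe the proof. A Carleman weight should have a Hessian with positive trace on the two-planes containing its gradient. If $g$ is smoothed at scale $r$, the usual construction of such a weight loses a factor $\exp(Cr^{\alpha-1})$, which is too much. We instead look for weights whose Hessian lies in the cone $\tr S\geq|S|$. By the Hahn--Banach theorem the obstruction to their existence is a tensor field with values in the same cone. We regard this field as the second fundamental form of an initial data set for the Einstein equations, where it contributes non-negative energy. It is then excluded by the level set method of Stern \cite{St}, in the spacetime form of Hirsch, Kazaras and Khuri \cite{HKK}. This step uses the Gauss--Bonnet theorem and is specific to three dimensions.

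Our radial form of the level set inequality is close to \cite{AMO}, and its stability under $C^0$ perturbations is related to \cite{MY}. The duality is of the kind used by Harvey and Lawson \cite{HL}, and the argument was suggested by the energy estimate for harmonic currents of Forn\ae ss and Sibony \cite{FS}.

The weights obtained in this way are rough and may have critical points. The second part of the proof is a Carleman estimate that tolerates this. It includes a small convex correction obtained from a Monge--Amp\`ere equation. Adapted convex weights go back to Wolff \cite{Wo} and Koch and Tataru \cite{KT}.

\medskip\noindent
The plan of the paper is the following. The weights are constructed in section \ref{sec_weights}. In section \ref{sec_small} we prove the Carleman estimate and Theorem \ref{thm_ucp}. Theorem \ref{thm_runge} is proved in section \ref{sec_runge}. The appendix, section \ref{sec_app}, deals with the smoothing of the coefficients.

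\section{Weights from scalar curvature}\label{sec_weights}

\noindent
In this section $g$ is a smooth metric on a subset of $\R^3$, with scalar curvature $R_g$. Traces, norms of tensors, $\Delta$ and the Hessian $\nabla^2$ refer to $g$, while $|x|$ and balls are Euclidean. We say that $g$ is \emph{$\delta$-flat} if
$$
|g-I|\leq\delta,\qquad R_g\geq-\delta .
$$
This property is preserved when the coordinates are magnified.

\subsection{2-convex functions}
Let $\K$ be the closed convex cone of symmetric two-tensors $S$ with $\tr S\geq|S|$. It contains the non-negative tensors. It is the future cone of the Lorentzian form $\tr S\tr T-S:T$. Hence $S\in\K$ if and only if $T^\circ:S\geq0$ for all $T\in\K$, where
$$
T^\circ:=(\tr T)g-T\geq0 .
$$
The eigenvalues $s_1\leq s_2\leq s_3$ of a non-zero $S\in\K$ satisfy
\begin{equation}\label{eq_cone}
-\tfrac13\tr S\leq s_1,\qquad s_3\leq\tr S,\qquad s_1+s_2\geq\frac{s_2^2}{2\tr S}.
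\end{equation}
The first two follow directly from $|S|\le \tr S$. The last is clear if $s_1\geq-s_2/2$, and otherwise it follows from $s_1s_2+s_3(s_1+s_2)\geq0$.

As in \cite{TW}, a function is called \emph{2-convex} if its distributional Hessian is $\K$-valued. The Hessian is then a measure. For continuous $w$ and a constant $\kappa$, the condition that $\nabla^2w-\kappa g$ is $\K$-valued is a family of linear elliptic inequalities $T^\circ:\nabla^2w\geq\kappa\tr T^\circ$, with $T$ smooth and in the interior of $\K$. It is therefore preserved under finite maxima. The next estimate is well known in the Euclidean case \cite{TW}.

\begin{lem}\label{lem_L4}
If $|g-I|\leq1/2$ and $w$ is bounded and 2-convex in $B(0,1)$, then $\|\nabla w\|_{L^4(B(0,1/2))}\leq C\|w\|_{L^\infty}$, where $C$ is absolute.
\end{lem}

\begin{proof}
Since $w$ is bounded and subharmonic, $\nabla w\in L^2_{loc}$. Let a subscript $t$ denote standard mollification, and let $M_t\in\K$ be obtained by mollifying the components of $\nabla^2w$ in an orthonormal frame. Then $|\nabla^2w_t-M_t|\leq C_gt(\tr M_t+|\nabla w|_t)$ locally. By \eqref{eq_cone} we have $\tr M_t+2M_t(e,e)\geq\frac13\tr M_t$ for unit vectors $e$. So for small $t$
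$$
\dv(|\nabla w_t|^2\nabla w_t)\geq-C_gt|\nabla w|_t|\nabla w_t|^2 .
$$
Test this with $\zeta^4(w_t+\|w\|_{L^\infty})$, where $\zeta$ is a cutoff, and use H\"older's inequality. The claim follows since $t|\nabla w|_t\to0$ in $L^2_{loc}$.
\end{proof}

\subsection{An integral inequality}
Let $D_0:=\{1<|x|<5\}$, and let $g$ be smooth on $\ov D_0$. Let $|x_*|=3$ and $0<\varrho<1/20$, and put $B_*:=B(x_*,\varrho)$ and $B^*:=B(x_*,1/2)$. Given a $\K$-valued field $T\in C_0^\infty(B_*)$, we set $q:=\tr T$ and solve
\begin{equation}\label{eq_G}
\Delta G+q|\nabla G|=0\ \text{ in }D_0,\qquad G=1/|x|\ \text{ on }\p D_0 .
\end{equation}
This is the spacetime harmonic equation of \cite{HKK}. It can be read as a linear equation with a bounded drift, and so can the equation for the difference of two solutions. The maximum principle, elliptic estimates and the Leray--Schauder theorem give a unique solution $G\in C^2(\ov D_0)\cap W^{3,p}_{loc}$, $p<\infty$. It satisfies $1/5\leq G\leq1$ and depends continuously on $q$ in $C^1(\ov D_0)$. The functions $u:=1/G$ and $\lambda:=|\nabla u|$ satisfy
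\begin{equation}\label{eq_u}
\Delta u=2\lambda^2/u+q\lambda .
\end{equation}
Fix $f\in C_0^\infty((1,5))$ with $0\leq f\leq1$ and $f=1$ on $[2,4]$, and define
$$
\mathcal I(u):=8\pi\int_1^5f\,dt+\int_{D_0\setminus B^*}\Big(2f''(u)+\frac{6f'(u)}u\Big)\lambda^3 .
$$
Note that $\mathcal I$ involves no derivatives of the metric.

\begin{lem}\label{lem_stern}
If $2<u<4$ in $B^*$, then
$$
2\int T^\circ:\nabla^2u\ \geq\ 4\int_{B^*\setminus B_*}|\nabla\sqrt\lambda|^2-\mathcal I(u)+\int f(u)R_g\lambda .
$$
\end{lem}

\begin{proof}
In the set $\{\lambda>0\}$ let $e:=\nabla u/\lambda$, and let $K$ be the Gauss curvature of the level sets. Put $X:=\nabla\lambda-(\Delta u)e$. The Bochner formula and the Gauss equation give, as in \cite{St,HKK},
\begin{equation}\label{eq_stern}
2\dv X=\frac{|\nabla^2u|^2-(\Delta u)^2}{\lambda}+(R_g-2K)\lambda .
\end{equation}
The critical set makes a non-negative contribution to the distribution $\dv X$. Indeed, by the Bochner formula the functions $\Delta\sqrt{\lambda^2+t}$ are locally bounded below uniformly in $t>0$, and are non-negative almost everywhere on $\{\lambda=0\}$, so Fatou's lemma applies. The field $(\Delta u)e=(2\lambda/u+q)\nabla u$ is Lipschitz, and its divergence vanishes almost everywhere on $\{\lambda=0\}$.

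Almost every value of $u$ is regular, by the Morse--Sard theorem for $W^{3,p}$ functions in $\R^3$, $p>3$ \cite{Fi}. By the maximum principle, no union of components of a regular level set bounds a region contained in $D_0$. So each component encloses the inner sphere, and there is only one. Hence $\int_{\{u=t\}}K\leq4\pi$. Testing \eqref{eq_stern} with $f(u)$ and using the coarea formula, we get
\begin{equation}\label{eq_tested}
\begin{aligned}
\int f(u)\Big(\frac{|\nabla^2u|^2-(\Delta u)^2}\lambda+R_g\lambda\Big)
&\leq8\pi\int f\,dt-2\int f'(u)X\cdot\nabla u\\
&=8\pi\int f\,dt+\int\Big(2f''(u)+\frac{8f'(u)}u\Big)\lambda^3 .
\end{aligned}
\end{equation}
In the last step we integrated by parts, and used \eqref{eq_u} and that $qf'(u)=0$.

Write $\nabla^2u=H_0+H_1$, with $H_0:=\frac{\lambda^2}u(g-e\otimes e)\geq0$. Then $\tr H_1=q\lambda$ and $H_1e=\nabla\lambda$. Expanding the squares and using \eqref{eq_u} gives
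\begin{align*}
\frac{|\nabla^2u|^2-(\Delta u)^2}\lambda
&=\frac{|H_1|^2-q^2\lambda^2}\lambda-\frac{2q\lambda^2}u-\frac{2\lambda\nabla^2u(e,e)}u-\frac{2\lambda^3}{u^2}\\
&=\frac{|H_1|^2-q^2\lambda^2}\lambda-2\dv\frac{\lambda\nabla u}u .
\end{align*}
Since $|T|\leq q$ and $T^\circ:H_0\geq0$, we also have
$$
|H_1|^2-q^2\lambda^2=|H_1-\lambda T|^2+\lambda^2(q^2-|T|^2)-2\lambda T^\circ:H_1\geq|H_1-\lambda T|^2-2\lambda T^\circ:\nabla^2u .
$$
Outside $B_*$ the square on the right is at least $|\nabla\lambda|^2$. We insert the last two formulas in \eqref{eq_tested}. The divergence term contributes $2\int f'(u)\lambda^3/u$ to the left hand side, and the claim follows.
\end{proof}

\subsection{Approximation of the distance function}

\begin{prop}\label{prop_dist}
There is an absolute $\varrho>0$ such that for every $\eta>0$ there is $\delta>0$ with the following property. If $g$ is $\delta$-flat on $\ov D_0$ and $|x_*|=3$, then there is a continuous 2-convex function $w$ on $B(x_*,\varrho/2)$ with $\big|w-|x|\big|\leq\eta$.
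\end{prop}

\begin{proof}
\emph{Step 1. A Euclidean computation.} Let $\mathfrak m\geq0$ be a measure on $\ov B_*$ of small mass $m$, and let $G_1$ be its Euclidean Green potential in $D_0$. Put $u_{\mathfrak m}:=(1/|x|+G_1)^{-1}$ and $\lambda_{\mathfrak m}:=|\nabla u_{\mathfrak m}|$. We claim that for small $\varrho$ and $m\leq m_0(\varrho)$
\begin{equation}\label{eq_flat}
|\mathcal I(u_{\mathfrak m})|\leq Cm^2,\qquad
\inf_{t\in\R}\ \varrho^{-2}\int_{2\varrho<|x-x_*|<6\varrho}\big|\sqrt{\lambda_{\mathfrak m}}-t\big|^2\geq c\,m^2\varrho^{-3},
\end{equation}
where $c$ and $C$ are absolute.

Integration by parts gives $\mathcal I(|x|)=0$. The integrand in $\mathcal I$ is supported in two spherical shells, in which $G_1$ is harmonic and is $O(m)$ in $C^1$. By rotation invariance, the first variation of the integral over either shell depends only on the spherical mean $c_1/|x|+c_2$ of $G_1$. For $1/u=(1+c_1)/|x|+c_2$ this integral equals
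$$
4\pi\int(2t^2f''+6tf')(1-c_2t)^2\,dt,
$$
taken over $[1,2]$ or $[4,5]$. Its linear part is $-16\pi c_2\int(t^3f')'\,dt=0$. This proves the first estimate.

The first variation of $\lambda_{\mathfrak m}$ is $-|x|^2\p_{|x|}G_1-2|x|G_1$. Near $x_*$ the Green function is $(4\pi|x-y|)^{-1}$ plus a smooth function. It follows that $\pm(\lambda_{\mathfrak m}-1)\geq cm\varrho^{-2}$ on the ball of radius $\varrho$ about $x_*\pm4\varrho x_*/3$. This proves the second estimate.

We now fix $\varrho$ so small that the Poincar\'e inequality and \eqref{eq_flat} make the gradient term in Lemma \ref{lem_stern} exceed $\mathcal I$ by at least $m^2$.

\emph{Step 2. Compactness.} Fix a small $m>0$. For a solution of \eqref{eq_G} let $m(G):=\int q|\nabla G|$. We claim that if $\delta$ is small, then every solution with $m(G)\leq m$ satisfies
\begin{equation}\label{eq_alt}
\big\|u-|x|\big\|_{L^1(B_*)}\leq Cm,\qquad\int T^\circ:\nabla^2u\geq-C,
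\end{equation}
and that the last integral is positive if $m(G)=m$. The threshold for $\delta$ does not depend on $T$.

To see this, take a sequence of such solutions with $\delta\to0$. It is bounded in $H^1(D_0)$, because $G\leq1$ and $m(G)\le m$. Along a subsequence the measures $q|\nabla G|$ converge to some $\mathfrak m$, and $u\to u_{\mathfrak m}$ in $L^1$. Outside $\ov B_*$ the functions $G$ are harmonic for metrics that tend uniformly to $I$. By the De Giorgi--Nash and Meyers estimates, they converge uniformly away from $\ov B_*$, and in $W^{1,3}_{loc}(D_0\setminus\ov B_*)$. The maximum principle then gives $2<u<4$ in $B^*$. Both quantities in \eqref{eq_flat} pass to the limit, and $\int f(u)R_g\lambda\geq-C\delta$. The claim now follows from Lemma \ref{lem_stern} and Step 1.

\emph{Step 3. Duality.} With $C$ as in \eqref{eq_alt}, let
$$
\mathcal C:=\big\{w\in L^\infty(B_*)\,:\,1\leq w\leq5,\ \big\|w-|x|\big\|_{L^1(B_*)}\leq Cm\big\}.
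$$
Given $T$, let $G_s=1/u_s$ be the solution associated with $sT$, $s\geq0$. The function $m(G_s)$ is continuous and vanishes at $s=0$. If it takes the value $m$, then Step 2 gives $u_s\in\mathcal C$ with $\int T^\circ:\nabla^2u_s>0$. Otherwise $u_s\in\mathcal C$ and $\int T^\circ:\nabla^2u_s\geq-C/s$ for all $s>0$. In both cases
\begin{equation}\label{eq_sup}
\sup_{w\in\mathcal C}\,\langle\nabla^2w,T^\circ\rangle\geq0 .
\end{equation}
The set $\nabla^2\mathcal C$ is convex and weakly compact in the space of distributions. If it were disjoint from the closed cone of $\K$-valued distributions, a smooth compactly supported tensor field would separate the two strictly. Such a field has the form $T^\circ$ with $T$ $\K$-valued, which contradicts \eqref{eq_sup}. So $\mathcal C$ contains a 2-convex function $w$. By Lemma \ref{lem_L4} its $C^{1/4}$ norm on $B(x_*,\varrho/2)$ is bounded by an absolute constant. The $L^1$ bound then gives $|w-|x||\leq\eta$ there, if $m$ was chosen small enough.
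\end{proof}

\subsection{Strictly 2-convex weights}
We next glue these functions together and make them strictly 2-convex. The essential point is that the loss is only polynomial in the Lipschitz constant of $g$. We write
$$
D_1:=\{\tfrac12<|x|<6\},\qquad\Sigma_j:=\big\{\big||x|-3\big|<j\sigma\big\}.
$$

\begin{prop}\label{prop_weight}
There are absolute constants $\delta>0$, $\sigma\in(0,\frac1{100})$ and $V_0$ such that the following holds. If $g$ is $\delta$-flat on $D_1$ and $|\p g|\leq V$, with $V\geq V_0$, then there is a continuous $\varphi$ on $\Sigma_{10}$ such that $\big|\varphi-|x|^2\big|\leq\sigma/2$ and
$$
\nabla^2\varphi-4V^{-7}g-\tfrac1{32}\,d\varphi\otimes d\varphi\quad\text{is $\K$-valued.}
$$
\end{prop}

\begin{proof}
On a ball $B(y,\rho)$, an affine function of slope one differs by $O(\rho/L)$ from $|x-x_0|+\text{const}$, for a suitable $x_0$ with $|y-x_0|=L\rho$. Fix $L$ large and apply Proposition \ref{prop_dist} after translating and scaling. If $\delta$ is small, we find an absolute $\rho_0\in(0,1/8)$ with this property: for $2\leq|y|\leq4$ and $\rho\leq\rho_0$, every affine function of slope at most $4\rho$ is within $\rho^2/10$ of a continuous 2-convex function on $B(y,\rho)$.

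Consider the following statement $P(\rho,\kappa)$: whenever $\big||y|-3\big|\leq1-4\rho$, there is a continuous $w_y:B(y,\rho)\to[-1,0]$ such that $\nabla^2w_y-\kappa g$ is $\K$-valued. For $\rho\leq c/V$ the function $|x-y|^2/\rho^2-1$ shows that $P(\rho,1)$ holds.

We claim that $P(\rho,\kappa)$ implies $P(2\rho,\kappa/60)$ if $\rho\leq\rho_0$. Given $z$, let $y$ run over a finite $\rho/10$-net in $B(z,2\rho)$. Let $\psi_y$ be a 2-convex approximation as above of the affine function $|x-z|^2-|x-y|^2$, and put
$$
\psi(x):=\max_{y:\,|x-y|<\rho}\Big(\psi_y(x)+\frac{\rho^2}{10}w_y(x)\Big),\qquad x\in B(z,2\rho).
$$
A term with $|x-y|\geq0.9\rho$ is at most $|x-z|^2-0.71\rho^2$, and a term with $|x-y|\leq0.1\rho$ is at least $|x-z|^2-0.21\rho^2$. So no term is active near the boundary of its ball, and $\nabla^2\psi-\frac1{10}\rho^2\kappa g$ is $\K$-valued. Since $-\rho^2\leq\psi\leq5\rho^2$, the function $(\psi-5\rho^2)/(6\rho^2)$ proves the claim. After at most $\log_2(CV)$ steps we obtain $P(\rho_0,cV^{-6})$.

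Let $\rho_1:=\min(\rho_0,\varrho/2)$ and $\sigma:=\rho_1/40$. For $|y|=3$ let $d_y(x):=|x+y/10|-3/10$. Then $d_y\leq|x|$, with equality on the ray through $y$. Moreover $d_y\leq|x|-c_0$ at the points of $\Sigma_{10}$ with $|x-y|\geq\rho_1/2$, where $c_0>0$ is absolute. Put $\eta:=\min(c_0/8,\sigma/60)$. After decreasing $\delta$, Proposition \ref{prop_dist} gives 2-convex functions $\tilde d_y$ on $B(y,\rho_1)$ with $|\tilde d_y-d_y|\leq\eta$. Let $\psi$ now be the maximum of the functions $\tilde d_y+\eta w_y$, with $y$ in a sufficiently fine net on the sphere. As before, $\nabla^2\psi-c\eta V^{-6}g$ is $\K$-valued on $\Sigma_{10}$, and $|\psi-|x||\leq3\eta$.

Finally let $\varphi:=\psi^2$. By Lemma \ref{lem_L4} we may use the chain rule, which gives $\nabla^2\varphi=2\psi\nabla^2\psi+(2\psi^2)^{-1}d\varphi\otimes d\varphi$. Since $2\leq\psi\leq4$, the claim follows for large $V$.
\end{proof}

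\section{Propagation of smallness}\label{sec_small}

\noindent
Let $V$ be a large parameter, and set
\begin{equation}\label{eq_par}
\kappa:=V^{-7},\quad\tau:=V^{2400},\quad r:=V^{-2}\tau^{-1/2},\quad\ell:=V^{-11}\tau^{-1/2},\quad N:=V^{16}\tau^{1/2}.
\end{equation}
In the first two subsections $g$ is a $\delta$-flat metric on $D_1$, with $\delta$ from Proposition \ref{prop_weight}, and
\begin{equation}\label{eq_gbounds}
|\p^jg|\leq Vr^{1-j},\qquad1\leq j\leq4 .
\end{equation}
The implicit constants there are absolute, and $o(1)$ refers to $V\to\infty$. Components of tensors are taken in the orthonormal frame given by the columns of $g^{-1/2}$.

\subsection{Regularization of the weight}

\begin{prop}\label{prop_reg}
For large $V$ there is a smooth $\Phi$ on $\Sigma_8$ with $\big|\Phi/\tau-|x|^2\big|\leq\sigma$, and a decomposition
$$
\nabla^2\Phi=S+B'+\mathcal E,\qquad S=B-b_0g,\qquad B\geq0,\quad b_0\geq0,
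$$
with the following properties. Here $Y:=\nabla\Phi$, $\lambda:=|Y|$, $h:=\tr B$ and $\Lambda^2:=\lambda^2+h$.
\begin{itemize}
\item[(a)] $S-\kappa\tau g\in\K$ and $h\leq2\tr S$. The eigenvalues of $S$ satisfy $s_1+s_2\geq b_0^2/(2h)$.
\item[(b)] $Y\otimes Y/\tau\lesssim B'\lesssim hg$, and $|\mathcal E|\lesssim\kappa(\lambda+h/\sqrt\tau)=o(h)$.
\item[(c)] For $j=1,2$ we have $\pm\p^jB\lesssim\ell^{-j}B$, $|\p^jb_0|\lesssim\ell^{-j}h$ and $|\nabla^{2+j}\Phi|\lesssim N^jh$.
\item[(d)] $V^{150}\tau\leq\Lambda^2\leq\tau^C$ on $\Sigma_6$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal X$ be the set of convex functions $\chi$ on $\ov{B(0,5)}$ whose supremum norm and Lipschitz constant are at most $V^{-9}$. For $\chi\in\mathcal X$ let $\psi:=\varphi+\chi$, with $\varphi$ from Proposition \ref{prop_weight}, and let $M:=\nabla^2\psi-\frac1{128}d\psi\otimes d\psi$. The Euclidean Hessian $\p^2\chi\geq0$ differs from $\nabla^2\chi$ by $O(V^{-8})$. Hence
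\begin{equation}\label{eq_Mcone}
M-\p^2\chi-2\kappa g-\tfrac1{128}d\psi\otimes d\psi\quad\text{is $\K$-valued.}
\end{equation}
Let $M^-$ be the negative part of the smallest eigenvalue of the measure $M$. Let $k:=c\exp(-\sqrt{1+|x|^2})$ have integral one, and let $k_\ell:=\ell^{-3}k(\cdot/\ell)$. Fix a cutoff $\zeta\in C_0^\infty(\Sigma_{10})$ that equals one on $\Sigma_9$, and write $[F]:=\tau k_\ell*(\zeta F)$. We define
$$
\Phi:=[\psi],\qquad S:=[M],\qquad b_0:=[M^-],\qquad B:=[M+M^-g].
$$
We first show that (a)--(c) hold for every $\chi\in\mathcal X$.

Part (a) follows from \eqref{eq_cone} and \eqref{eq_Mcone}. For its last statement we use that $s_1+s_2$ is concave, and that $[(M^-)^2/\tr M]\geq[M^-]^2/[\tr M]$.

By Lemma \ref{lem_L4}, the $L^4$ norm of $d\psi$ on $\supp\zeta$ is $O(1)$, and hence so is the mass of $M$. This gives the upper bound in (d). It also shows that the region $|x-y|\geq V\ell$ contributes $O(e^{-V/2})$ to all our convolutions, so we can ignore it. Put $\bar\lambda:=[|d\psi|]$. By \eqref{eq_Mcone}
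$$
h\gtrsim\kappa\tau+[|d\psi|^2]\geq\kappa\tau+\bar\lambda^2/\tau\geq\kappa^{1/2}\bar\lambda .
$$
The $L^1$ Poincar\'e inequality for the log-concave density $k$ gives $\bar\lambda\lesssim\lambda+\ell(h+V\bar\lambda)$, so that $\bar\lambda\lesssim\lambda+\ell h$. Over a distance $V\ell$ the frame varies by $O(V^2\ell)$, and the Christoffel symbols by $O(V^2\ell/r)=O(\kappa)$. Therefore
$$
\nabla^2\Phi=S+\tfrac1{128}[d\psi\otimes d\psi]+O(V^2\ell h+\kappa\bar\lambda),\qquad
[d\psi]=Y+O(V^2\ell\bar\lambda).
$$
Since $[d\psi\otimes d\psi]\geq[d\psi]\otimes[d\psi]/\tau$, part (b) holds with
$$
128B':=[d\psi\otimes d\psi]-[d\psi]\otimes[d\psi]/\tau+Y\otimes Y/\tau .
$$
Part (c) follows from $|\p^jk_\ell|\lesssim\ell^{-j}k_\ell$, from \eqref{eq_gbounds}, and from $|\p^{2+j}\Phi|\lesssim\ell^{-j}(h+V\bar\lambda)\lesssim\ell^{-j}V^5h$.

It remains to choose $\chi$ so that the lower bound in (d) holds. Let $s:=V^{150}\sqrt\tau$. By (a), (b) and \eqref{eq_cone} we have $\Delta\Phi\gtrsim\kappa\tau$ and $\nabla^2\Phi\leq(1+o(1))(\Delta\Phi)g$. Thus
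$$
\dv\frac Y{(\lambda^2+s^2)^{1/4}}=\frac1{(\lambda^2+s^2)^{1/4}}\Big(\Delta\Phi-\frac{\nabla^2\Phi(Y,Y)}{2(\lambda^2+s^2)}\Big)\gtrsim\frac{\kappa\tau}{(\lambda^2+s^2)^{1/4}} .
$$
We integrate this against a cutoff and use $\int\lambda^{1/2}\lesssim\tau^{1/2}$. This gives
$$
|\{\lambda\leq2s\}\cap\Sigma_7|\lesssim\kappa^{-1}(s/\tau)^{1/2}=V^{-518}.
$$
Let $F_\chi:=V^{453}\zeta_1(x)\zeta_2(\lambda/s)$. Here $\zeta_1\in C_0^\infty(\Sigma_7)$ is a cutoff that equals one near $\ov\Sigma_6$, and $\zeta_2$ is a cutoff that equals one on $[0,1]$ and vanishes on $[2,\infty)$. Then $\int F_\chi\lesssim V^{-65}$.

Let $\chi'$ be the convex Alexandrov solution of $\det\p^2\chi'=F_\chi$ in $B(0,6)$ with zero boundary values. It is unique, it depends continuously on $F_\chi$, and $|\chi'|\lesssim(\int F_\chi)^{1/3}$, see \cite{Gu}. By convexity the same bound holds for its Lipschitz constant on $B(0,5)$. So $\chi\mapsto\chi'$ maps the compact convex set $\mathcal X$ continuously into itself. We let $\chi$ be a fixed point, which exists by Schauder's theorem. Then $\tr\p^2\chi\gtrsim F_\chi^{1/3}$.

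Suppose that $\Lambda^2<V^{150}\tau$ at some $x\in\Sigma_6$. By (b) and (c), on $B(x,\ell)$ we then have $|\nabla^2\Phi|\lesssim h\lesssim V^{150}\tau$, and so $\lambda\lesssim V^{139}\sqrt\tau$. Hence $F_\chi=V^{453}$ on this ball. Now \eqref{eq_Mcone} gives $h(x)\gtrsim V^{151}\tau$, a contradiction.
\end{proof}

\subsection{A Carleman estimate}
Near the critical points of $\Phi$ we will use the following Liouville theorem.

\begin{lem}\label{lem_liou}
Let $Q$ be a real quadratic polynomial on Euclidean $\R^3$ with $\p^2Q\in\K\setminus\{0\}$. If $u$ is harmonic and $(1+|y|)^{-2}e^Qu\in L^2$, then $u=0$.
\end{lem}

\begin{proof}
We diagonalize $\p^2Q$. Interior estimates on balls of radius $(1+|y|)^{-1}$ bound $u$ and its derivatives by $C\exp(C|y|-\frac12\sum s_iy_i^2)$. We have $s_3>0$, and by \eqref{eq_cone} either $s_1+s_2>0$ or $s_1=s_2=0$.

Consider the first case. If $u\neq0$, let $u_k:=\int u\,y_3^k\,dy_3$ be the first moment that does not vanish identically. It is harmonic in $z=y_1+iy_2$. The entire function $e^{(s_1-s_2)z^2/4}\p_zu_k$ is $O(e^{C|z|-(s_1+s_2)|z|^2/4})$, so it vanishes. Thus $u_k$ is constant. As it decays along the $y_2$-axis, it is zero, which is a contradiction.

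In the second case $\hat u:=\int ue^{-i\xi y_3}dy_3$ solves $\Delta\hat u=\xi^2\hat u$ in the plane and is $O(e^{C|z|})$. Its mean over a circle of radius $t$ is its value at the center times the Bessel function $I_0(|\xi|t)$. So $\hat u=0$ for $|\xi|>C$, and then for all $\xi$ by analyticity.
\end{proof}

\begin{prop}\label{prop_carl}
For large $V$ and all $w\in H^2$ with compact support in $\Sigma_5$ we have
$$
\|\Lambda^2e^\Phi w\|_{L^2}\lesssim\sqrt\tau\,\|e^\Phi\Delta w\|_{L^2}.
$$
\end{prop}

\begin{proof}
We may assume that $v:=e^\Phi w$ is real and smooth. Write $\mathcal L:=e^\Phi\Delta e^{-\Phi}=\mathcal L_+-\mathcal L_-$, where $\mathcal L_+:=\Delta+\lambda^2$ and $\mathcal L_-:=2Y\cdot\nabla+\Delta\Phi$. For a symmetric tensor $T$ let $T\{v\}:=T(\nabla v,\nabla v)+T(Y,Y)v^2$. Integration by parts gives the usual identity
\begin{equation}\label{eq_id}
\|\mathcal Lv\|^2=\|\mathcal L_+v\|^2+\|\mathcal L_-v\|^2+4\int\nabla^2\Phi\{v\}-\int(\Delta^2\Phi)v^2 .
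\end{equation}

\emph{Step 1. Splitting the Hessian.} Let $\beta_i:=s_i+b_0$ be the eigenvalues of $B$, and set
$$
P:=B^2/h,\qquad b:=b_0+(\beta_1\beta_2+\beta_1\beta_3+\beta_2\beta_3)/h .
$$
Then $b$ is smooth and comparable to $\beta_2\geq\kappa\tau$, and $B\lesssim P+bg$. By (a) and \eqref{eq_cone} we have $s_1+s_2\gtrsim\kappa\tau+\beta_2^2/h$. For $c_1\leq1/2$ the eigenvalues of $S':=S-c_1P$, in increasing order, are $s_i-c_1\beta_i^2/h$. We can therefore fix absolute constants $c_1,c_2>0$ so that $L:=c_2(\kappa\tau+b^2/h)$ satisfies
\begin{equation}\label{eq_levi}
S'\geq-bg,\qquad4L\leq b,\qquad\text{the trace of $S'$ on every two-plane is at least }4L .
\end{equation}
By (c), the $j$th derivatives of $S',b,L$ and $h$ are $O(N^jh)$ for $j\leq2$. Define
$$
\Theta:=h^2+L\lambda^2+\lambda^4/\tau,\qquad\mathcal N:=\|\mathcal L_+v\|^2+\|\mathcal L_-v\|^2+\int\Theta v^2 .
$$
Since $\Theta\gtrsim\Lambda^4/\tau$, it suffices to prove $\mathcal N\lesssim\|\mathcal Lv\|^2$. By (d) we have $\Theta\gtrsim\kappa\tau\Lambda^2\geq V^{143}\tau^2$. It follows that
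\begin{equation}\label{eq_small}
N^2h+Vh\lambda+N\lambda\sqrt{hb}=o(\Theta).
\end{equation}
For the last term we use $b^2\lesssim Lh$, which bounds it by $CN(\kappa\tau)^{-1/4}\Theta^{7/8}$, and the relation $N^8(\kappa\tau)^{-2}=V^{142}\tau^2$. In particular $\Delta^2\Phi=o(\Theta)$.

Let $C_*\geq2$ be a constant to be fixed, and put
$$
Z:=\{\lambda^2\leq C_*h\},\qquad\mathcal Z:=\int_Z\big(h|\nabla v|^2+h^2v^2\big).
$$

\emph{Step 2. The term $S'$.} Fix a smooth non-decreasing $\vartheta$ with $\vartheta(x)\leq x$, which equals $x$ for $x\leq3$ and is constant for $x\geq4$. Where $\lambda>0$ set
$$
e:=Y/\lambda,\qquad t:=S'(e,e)+b\geq0,\qquad\gamma:=b\,\vartheta\Big(\frac{t-L}b\Big)-b .
$$
Then $|\gamma|\lesssim b$, and we claim that
\begin{equation}\label{eq_gamma}
S'(e,e)-\gamma\geq L,\qquad S'+\gamma g\geq-Ch\,e\otimes e .
\end{equation}
The first inequality is immediate. If $t-L\geq2b$, then $\gamma\geq b$ and the second is clear. Otherwise $S'+\gamma g=W-b'g$, with $W:=S'+bg\geq0$ and $b':=2b+L-t$. By \eqref{eq_levi} we have $W\geq b'+3L$ on $e^\perp$, and $b'+3L\leq3b$. For $\xi\perp e$ the Cauchy--Schwarz inequality gives
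$$
W(\xi+xe,\xi+xe)\geq\Big(1-\frac Lb\Big)W(\xi,\xi)-\frac{bt}Lx^2\geq b'|\xi|^2-Chx^2,
$$
since $t\lesssim b$ and $b^2\lesssim Lh$. This proves \eqref{eq_gamma}.

Let $N_1:=N+h/\lambda$. On balls of radius $c/N_1$ the functions $\lambda$ and $h$ vary by bounded factors, and $|\nabla^jt|\lesssim N_1^jh$ for $j\leq2$. As $t,b$ and $L$ are non-negative, Taylor's formula gives $|\nabla F|^2\lesssim N_1^2hF$ for each $F\in\{t,b,L\}$. The second derivatives of $(x,b)\mapsto b\vartheta(x/b)$ are $O(1/b)$, and vanish unless $x\lesssim b$. Hence $|\nabla^j\gamma|\lesssim N_1^jh$ for $j\leq2$.

Let $\tilde\gamma:=\zeta_3(\lambda^2/(C_*h))\gamma$, where $\zeta_3$ vanishes on $[0,1/2]$ and equals one on $[1,\infty)$. Then $\tilde\gamma^2\lesssim L\lambda^2/C_*$ and $|\Delta\tilde\gamma|\lesssim N^2h+h^2/C_*$. So
$$
\int\tilde\gamma\big(|\nabla v|^2-\lambda^2v^2\big)=-\int\tilde\gamma v\mathcal L_+v+\frac12\int(\Delta\tilde\gamma)v^2\leq\big(CC_*^{-1/2}+o(1)\big)\mathcal N .
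$$
Outside $Z$, \eqref{eq_gamma} gives $S'\{v\}+\tilde\gamma(|\nabla v|^2-\lambda^2v^2)\geq L\lambda^2v^2-Ch(e\cdot\nabla v)^2$, and there we have $h(e\cdot\nabla v)^2\lesssim C_*^{-1}(|\mathcal L_-v|^2+h^2v^2)$. On $Z$ all these terms are bounded by a multiple of $C_*(h|\nabla v|^2+h^2v^2)$. Thus
\begin{equation}\label{eq_Sterm}
\int S'\{v\}\geq\int L\lambda^2v^2-\big(CC_*^{-1/2}+o(1)\big)\mathcal N-CC_*\mathcal Z .
\end{equation}

\emph{Step 3. The other terms.} Since $P\geq0$, we have
$$
\int P\{v\}\geq-2\int vP(Y,\nabla v)=\int\big(P:\nabla^2\Phi+(\dv P)\cdot Y\big)v^2 .
$$
As $s_2\geq|s_1|$, we have $P:S=\sum\beta_i^2s_i/h\geq\beta_3^2s_3/h\gtrsim h^2$. By (b) this gives $P:\nabla^2\Phi\gtrsim h^2$. The matrix inequality in (c) implies $|(\p B)Y|\lesssim N\sqrt{hB(Y,Y)}$. Together with $B\lesssim P+bg$ and \eqref{eq_small} this yields
$$
|(\dv P)\cdot Y|\leq CN\sqrt{hB(Y,Y)}+CVh\lambda\leq P(Y,Y)+o(\Theta).
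$$
Using also (b) for $B'$, we obtain
\begin{equation}\label{eq_Pterm}
\int P\{v\}\geq c\int h^2v^2-o(\mathcal N),\qquad\int B'\{v\}\geq c\int\frac{\lambda^4}\tau v^2 .
\end{equation}
Next let $\varpi:=\Lambda+h/\sqrt\tau$. Since $\Lambda\geq N$, we have $|\nabla\Lambda|\lesssim\Lambda^2$ and $|\nabla\varpi|\lesssim\Lambda\varpi$. Moreover $\varpi\Lambda^2\lesssim\kappa^{-1/2}\Theta$ and $\varpi^2\lesssim\Theta$. Pairing $\mathcal L_+v$ with $\varpi v$ shows that $\int\varpi(|\nabla v|^2+\lambda^2v^2)\lesssim\kappa^{-1/2}\mathcal N$. As $|\mathcal E|\lesssim\kappa\varpi$, we get $\int\mathcal E\{v\}=o(\mathcal N)$.

We insert this, \eqref{eq_Sterm} and \eqref{eq_Pterm} in \eqref{eq_id}, and fix $C_*$ large. The result is
\begin{equation}\label{eq_almost}
\mathcal N\lesssim\|\mathcal Lv\|^2+\mathcal Z .
\end{equation}

\emph{Step 4. Removing $\mathcal Z$.} For $x_0\in Z\cap\Sigma_5$ let $\rho:=h(x_0)^{-1/2}$. By (d), $N\rho=o(1)$. We claim that for every $\eta>0$ there is $n$ such that, for $V\geq n$ and all such $x_0$,
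\begin{equation}\label{eq_local}
\int_{B(x_0,\rho)}\big(h|\nabla v|^2+h^2v^2\big)\leq\int_{B(x_0,n\rho)}\Big(\frac{\eta\,h(x_0)^2v^2}{(1+|x-x_0|/\rho)^{4}}+n|\mathcal Lv|^2\Big).
\end{equation}
If not, take a sequence of counterexamples with $n\to\infty$, and rescale by $x=x_0+\rho y$. Along a subsequence the metrics converge in $C^1_{loc}$ to a constant metric. By (a)--(c) and the definition of $Z$, the functions $\Phi-\Phi(x_0)$ converge in $C^2_{loc}$ to a quadratic polynomial $Q$ with Hessian in $\K\setminus\{0\}$. Normalize $v$ in $H^1(B(0,1))$. Then $(1+|y|)^{-2}v$ is bounded in $L^2(B(0,n))$, and the rescaled $\mathcal Lv$ tends to zero in $L^2_{loc}$. By interior $H^2$ estimates a subsequence converges in $H^1_{loc}$ to some $v\neq0$ for which $e^{-Q}v$ is harmonic. This contradicts Lemma \ref{lem_liou}.

Cover $Z\cap\supp v$ by balls $B(x_i,\rho_i)$ of this kind, such that the balls $B(x_i,\rho_i/5)$ are disjoint. For fixed $n$ and large $V$, the function $h$ varies by a factor at most two on $B(x_i,n\rho_i)$. So at each point $x$, the sum of $(1+|x-x_i|/\rho_i)^{-4}$ over the balls $B(x_i,n\rho_i)$ containing $x$ is bounded independently of $n$. Summing \eqref{eq_local} gives $\mathcal Z\leq C\eta\,\mathcal N+C_\eta\|\mathcal Lv\|^2$. For small $\eta$ this and \eqref{eq_almost} complete the proof.
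\end{proof}

\noindent
We also need a version that allows two derivatives on the right hand side.

\begin{cor}\label{cor_carl}
Let $w,F_0,F_1,F_2\in L^2$ have compact support in $\Sigma_4$, and suppose that $\Delta w=F_0+\p_jF_1^j+\p_j\p_kF_2^{jk}$. Then for large $V$
$$
\|\Lambda^2e^\Phi w\|_{L^2}\lesssim\sqrt\tau\sum_{i=0}^2\|\Lambda^ie^\Phi F_i\|_{L^2}.
$$
\end{cor}

\begin{proof}
The weight $W:=\Lambda^{-2}e^{-\Phi}$ satisfies $|\nabla\log W|\lesssim\Lambda$. Let $C_0$ be a large absolute constant, and let $z\in H_0^1(\Sigma_6)$ solve $(-\Delta+C_0\Lambda^2)z=F$. Testing with $\Lambda^2W^2z$, and then using interior estimates on balls of radius $c/\Lambda$, we get
$$
\|\Lambda^{2-i}W\p^iz\|_{L^2(\Sigma_5)}\lesssim\|WF\|_{L^2(\Sigma_6)},\qquad i=0,1,2 .
$$
Derivatives of $g$ cause no loss here, since $V\leq\Lambda$ and $V/r\leq\Lambda^2$. By transposition there is $w_1$ with $(-\Delta+C_0\Lambda^2)w_1=\Delta w$ in $\Sigma_6$ and
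$$
\|\Lambda^2e^\Phi w_1\|_{L^2(\Sigma_6)}\lesssim\sum_i\|\Lambda^ie^\Phi F_i\|_{L^2} .
$$
Now $\Delta(w+w_1)=C_0\Lambda^2w_1$. Apply Proposition \ref{prop_carl} to $\zeta(w+w_1)$, where $\zeta\in C_0^\infty(\Sigma_5)$ equals one near $\ov\Sigma_4$. Near $\supp\nabla\zeta$ the function $w_1$ solves the homogeneous equation, so the Caccioppoli inequality bounds the commutator by $C\|\Lambda^2e^\Phi w_1\|$. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm_ucp}}
Let $\alpha:=1-10^{-4}$. Constants may now depend on the medium. We fix a point of $D$ and use the coordinates of Lemma \ref{lem_smooth}, with a small absolute $\delta'$. Let $V$ be large, and let $r=V^{-1202}$ as in \eqref{eq_par}. Then $r^{2\alpha-2}\leq V^{1/4}$, so the $j$th derivatives of $g_r$ and $a_r$ are $O(V^{1/4}r^{1-j})$.

Our weight increases outwards, whereas we want to propagate smallness outwards. We therefore make a Kelvin transform. Let $k$ be the $g_r$-harmonic function on $\{1<|x|<20\}$ with boundary values $3/|x|$. It tends uniformly to $3/|x|$ as $\delta'\to0$. Interior estimates, first at scale $V^{-1/4}$ and then at scale $r$, give $|\p^jk|\lesssim V^{1/4}r^{1-j}$ for $3/2\leq|x|\leq18$ and $1\le j\le 4$. The metric $k^4g_r$ has scalar curvature $k^{-4}R_{g_r}$. Let $\iota(x):=9x/|x|^2$. If $\delta'$ is small, then
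$$
\tilde g:=\iota^*(k^4g_r)
$$
is $\delta$-flat on $D_1$ and satisfies \eqref{eq_gbounds}. Let $\Phi$ be its weight.

We pull back $E$ and $H$ by $\iota$ as one-forms, and transform $\veps$, $\mu$ and $J$ accordingly, keeping the notation. The system keeps its form, up to a change of sign due to orientation. In the new coordinates $\veps=\tilde\veps+O(Vr)$, where $\tilde\veps=\tilde a\tilde g^{-1}$, the function $\tilde a$ is comparable to one, $|\p\tilde a|\lesssim V$ and $|\p^2\tilde a|\lesssim V/r$. The same holds for $\mu$, as we see by mollifying $a'/a$ at scale $r$.

Let $\zeta\in C_0^\infty(\Sigma_4)$ equal one on $\Sigma_3$. Put $e:=\zeta E$ and $X:=(|J|+|\nabla\zeta||U|)1_{\supp\zeta}$. By \eqref{eq_M} we have $|\nabla\times e|\lesssim|\zeta U|+X$ and
$$
\nabla\cdot(\tilde\veps e)=\nabla\cdot f_1+f_0,\qquad|f_1|\lesssim Vr|\zeta U|+X,\qquad|f_0|\lesssim X .
$$
These relations also hold for $U=E=\nabla u$, and nothing else about the equations will be used. For each component,
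$$
\p_k(\tilde\veps^{kl}\p_le_i)=\p_i(\nabla\cdot f_1+f_0)-\p_k\big((\p_i\tilde\veps^{kl})e_l\big)+\p_k\big(\tilde\veps^{kl}(\p_le_i-\p_ie_l)\big).
$$
We divide by $\tilde a$ and move the smooth coefficients inside the derivatives. This puts $\Delta_{\tilde g}e_i$ in the form of Corollary \ref{cor_carl}, with
$$
|F_2|\lesssim Vr|\zeta U|+X,\qquad|F_1|\lesssim V(|\zeta U|+X),\qquad|F_0|\lesssim Vr^{-1}(|\zeta U|+X).
$$
The field $\zeta H$ is treated in the same way. By \eqref{eq_par} and (d) we have
$$
\sqrt\tau\Big(Vr+\frac V\Lambda+\frac V{r\Lambda^2}\Big)\lesssim V^{-1}.
$$
So the terms containing $\zeta U$ can be absorbed, and we obtain
$$
\|e^\Phi\zeta U\|_{L^2}\lesssim\tau^C\|e^\Phi X\|_{L^2}.
$$
We have $\Phi\geq(9-7\sigma)\tau$ on $\Sigma_1$, and $\Phi\leq(9-16\sigma)\tau$ where $|x|\leq3-3\sigma$. The other part of $\supp\nabla\zeta$ is mapped by $\iota$ into $B(0,3)$. Undoing the inversion, we get for all large $\tau$
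$$
\|U\|_{L^2(B(0,3+\sigma))}\lesssim e^{C\tau}\big(\|U\|_{L^2(B(0,3))}+\|J\|_{L^2(B(0,20))}\big)+e^{-\sigma\tau}\|U\|_{L^2(B(0,20))}.
$$
Optimizing in $\tau$ gives \eqref{eq_ucp} for these three balls.

In the original coordinates the balls are concentric ellipsoids. By Lemma \ref{lem_smooth}, for centers in a compact subset of $D$ they have bounded eccentricity, and can be taken of any size below a fixed threshold. Iterating at a fixed center, we propagate smallness from an arbitrarily small ball to a ball of fixed radius. A finite chain of such balls gives \eqref{eq_ucp}, as in \cite[Section 5]{ARRV}. \qed

\section{Runge approximation}\label{sec_runge}

\noindent
We now deduce Theorem \ref{thm_runge} by the duality argument of \cite{RS,Po}. Fix a non-empty open set $\Gamma'\subset\subset\Gamma$. Let $\mathcal V\subset\mathcal S_\Omega$ be the Hilbert space of solutions with $\supp(\nu\times E)\subset\ov{\Gamma'}$, and let $\mathcal A:\mathcal V\to L^2(A)^6$ be the restriction operator. For $F=(F_1,F_2)\in L^2(A)^6$, extended by zero, let $W=(W_1,W_2)$ solve
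$$
\nabla\times W_1+i\omega\mu W_2=F_2,\qquad\nabla\times W_2-i\omega\veps W_1=F_1,\qquad\nu\times W_1|_{\p\Omega}=0 .
$$

\subsection{A quantitative unique continuation estimate}

\begin{prop}\label{prop_qucp}
For $D'\subset\subset\Omega\setminus\ov A$ there are $C>0$ and $\theta\in(0,1)$ such that
$$
\|W\|_{L^2(D')}\leq C\|\mathcal A^*F\|^\theta\|F\|^{1-\theta}.
$$
\end{prop}

\begin{proof}
For $(E,H)\in\mathcal V$, integration by parts gives
$$
(\mathcal A(E,H),F)=\int_\Omega\big(E\cdot\nabla\times\ov W_2-\nabla\times E\cdot\ov W_2\big),
$$
which is the pairing of the tangential traces of $E$ and $W_2$. Let $\zeta$ be a cutoff that equals one on a small ball $B_0$ centered on $\Gamma'$, with $\supp\zeta\cap\p\Omega\subset\Gamma'$ and $\supp\zeta\cap\ov A=\emptyset$. By well-posedness and the duality of the tangential trace spaces, the trace of $\zeta W_2$ has norm $O(\|\mathcal A^*F\|)$. Let $W_0\in\Hcurl\Omega$ be an extension of this trace, with the same bound.

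Extend $(W_1,W_2-W_0)$ by zero to the connected set $D:=(\Omega\setminus\ov A)\cup B_0$. The extension solves \eqref{eq_M} with frequency $-\omega$ and a source of norm $O(\|\mathcal A^*F\|)$. It has norm $O(\|F\|)$, and it vanishes on a ball in $B_0\setminus\ov\Omega$. The claim follows from Theorem \ref{thm_ucp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_runge}}
Let $U\in\mathcal S_{A'}$, and let $\zeta\in C_0^\infty(A')$ equal one near $\ov A$. We pair the equation for $W$ with $\zeta U$ and integrate by parts. Only the terms containing $\nabla\zeta$ remain, so Proposition \ref{prop_qucp} gives
$$
|(U,F)_{L^2(A)}|\leq C\|U\|_{L^2(A')}\|\mathcal A^*F\|^\theta\|F\|^{1-\theta}.
$$
For $t>0$ let $F$ be the spectral projection of $U|_A$ associated with $\mathcal A\mathcal A^*$ and the interval $[0,t^2)$. Then $(U,F)=\|F\|^2$ and $\|\mathcal A^*F\|\leq t\|F\|$, so that $\|F\|\leq Ct^\theta\|U\|_{L^2(A')}$. Moreover $U|_A-F=\mathcal AU'$ for some $U'\in\mathcal V$ with $\|U'\|_{\mathcal V}\leq t^{-1}\|U\|_{L^2(A)}$. We take $t:=j^{-1/\theta}$ and $U_j:=U'$. The equations bound the curl of $U-U_j$ in $A$ by its $L^2$ norm. This proves both estimates, with $m=1/\theta$.

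Finally suppose that $\mathcal A^*F=0$. Then $W=0$ in $\Omega\setminus\ov A$. If $\p A$ is Lipschitz, both tangential traces of $W$ vanish on it, and hence $F$ is orthogonal to $\mathcal S_A$. This proves the density. \qed

\section{Appendix: Smoothing of the coefficients}\label{sec_app}

\noindent
The use of Ricci flow in connection with (S) is due to Bamler \cite{Ba}, see also \cite{BG}. We need the following result of Koch and Lamm \cite[Theorem 4.3]{KL}. If $\|g_0-I\|_{L^\infty(\R^3)}$ is small, the Ricci--DeTurck flow has a global solution $g(t)$ with initial value $g_0$, and
$$
|\p^j(g(t)-I)|\leq C_jt^{-j/2}\|g_0-I\|_{L^\infty}.
$$
The solution is unique among small solutions. It depends analytically on $g_0$, and hence is Lipschitz in $g_0$ in the supremum norm when the data are small. It is smooth up to $t=0$ if $g_0-I\in C_0^\infty$, see also \cite{Ap}.

\begin{lem}\label{lem_smooth}
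Let the medium be $\alpha$-admissible in $D$, with $1/2<\alpha<1$, and let $\delta'>0$. Around $x_0\in D$ choose linear coordinates in which $g(x_0)=I$, and magnify them by any sufficiently large factor. Then for all small $r$ there are a $\delta'$-flat metric $g_r$ and a smooth function $a_r$ on $\ov{B(0,20)}$, with $C^{-1}\leq a_r\leq C$ and
$$
|\veps-a_rg_r^{-1}|\leq Cr^\alpha,\qquad|\p^jg_r|+|\p^ja_r|\leq Cr^{2\alpha-1-j},\quad1\leq j\leq4 .
$$
The threshold for the magnification is locally uniform in $x_0$.
\end{lem}

\begin{proof}
Let $\hat a$ be the mollification of $a$ at scale $r$.

\emph{Case (S).} After a first magnification, $g-I$ is small in $C^\alpha(B(0,3))$, and the approximating metrics $g_n$ have scalar curvature at least $-1$ there. Let $\zeta\in C_0^\infty(B(0,3))$ equal one on $B(0,2)$. Let $g(t)$ and $g_n(t)$ be the flows starting from $I+\zeta(g-I)$ and $I+\zeta(g_n-I)$.

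By translation invariance and Lipschitz dependence, the difference $g(t)(\cdot+z)-g(t)$ is $O(|z|^\alpha)$. It solves a linear parabolic system whose coefficients are controlled at scale $\sqrt t$, so its $j$th derivatives are $O(|z|^\alpha t^{-j/2})$. Taking $|z|\leq\sqrt t$ and using the mean value theorem, we get $|\p^jg(t)|\lesssim t^{(\alpha-j)/2}$ for $j\geq1$. The equation then gives $|\p_tg|\lesssim t^{\alpha/2-1}$, and so $|g(t)-g|\lesssim t^{\alpha/2}$ on $B(0,2)$.

The scalar curvature $R$ of $g_n(t)$ satisfies
$$
\p_tR\geq g_n^{ij}\p_i\p_jR+X\cdot\p R+\tfrac23R^2,\qquad|X|\lesssim t^{-1/2},
$$
see \cite[Section 2.2]{BG}. Let $\rho(t):=2-C_1\sqrt t$. The function $-1-C_2(\rho(t)^2-|x|^2)^{-2}$ is a strict subsolution in $\{|x|<\rho(t)\}$. Indeed, its time derivative absorbs the drift when $C_1$ is large, and the quadratic term absorbs its second derivatives when $C_2$ is large. By the maximum principle $R\geq-C$ on $B(0,1)$ for small $t$, uniformly in $n$. This bound passes to $g(t)$. A second magnification turns it into $R\geq-\delta'$ on $\ov{B(0,20)}$. In the new coordinates, with time rescaled accordingly, we take $g_r:=g(r^2)$ and $a_r:=\hat a$.

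\emph{Case (W).} Since $p>3$, magnification makes $g-I$ small in $C^\alpha\cap W^{1,p}$ on $B(0,22)$. Let $\hat g$ be the mollification of $g$ at scale $r$, so that $|\p^j\hat g|\lesssim r^{\alpha-j}$. We can write
$$
R_{\hat g}\sqrt{\det\hat g}=\p_jX^j+X^0,\qquad|X^j|\lesssim|\p\hat g|,\quad|X^0|\lesssim|\p\hat g|^2 .
$$
As $W^{1,p}\subset L^\infty$ and $L^{p/2}\subset W^{-1,p}$, multiplication by this function has small norm from $W^{1,p}$ to $W^{-1,p}$. So the equation $-8\Delta_{\hat g}w+R_{\hat g}w=0$ in $B(0,21)$, with $w=1$ on the boundary, has a solution that is uniformly close to one. The metric $g_r:=w^4\hat g$ is scalar flat and close to $I$. We set $a_r:=w^4\hat a$.

At scale $r^{1-\alpha}$ the equation for $w$ is in divergence form, with Lipschitz leading coefficients and bounded lower order coefficients. The oscillation of $w$ on a ball of radius $r$ is therefore $O(r^{\alpha\beta})$ for every $\beta<1$, and in particular $O(r^{2\alpha-1})$. Schauder estimates at scale $r$ now give $|\p^jw|\lesssim r^{2\alpha-1-j}$, which proves the claim.
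\end{proof}

\end{document}
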